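\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Sharp bottom spectrum of rationally essential manifolds]
{Sharp Bottom Spectrum and Hyperbolic Rigidity of Rationally Essential Manifolds}
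\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed rationally essential manifold $(M^n,g)$ with
$\Sc_g\geq -n(n-1)$ satisfies $\lambda_1(\widetilde M,\widetilde g)\leq (n-1)^2/4$,
with equality only if $g$ is hyperbolic. This removes both the spin assumption
and the Strong Novikov Conjecture from a theorem of Jinmin Wang and Bo Zhu. More
generally, for every metric on $M$, the bottom spectrum of
$-\frac{4n}{n-1}\Delta+\Sc$ on the universal cover is nonpositive, and it
vanishes exactly for metrics of constant nonpositive curvature.
\end{abstract}
\maketitle

\section{Introduction}

The bottom spectrum of a complete Riemannian manifold $(X^n,g)$ is the number
\[
    \lambda_1(X,g)=\inf_{0\neq f\in C_c^\infty(X)}\frac{\int_X|\nabla f|^2}{\int_X f^2}.
\]
For hyperbolic space it equals $(n-1)^2/4$. Cheng \cite{Cheng} showed that no
larger value is possible when $\Ric_g\geq-(n-1)g$. Under the same curvature
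bound, X.~Wang proved that hyperbolic space is the only universal cover of a
closed manifold which attains this value (see \cite[Theorem~1.4]{XWang}).

If only the scalar curvature is bounded below, a topological assumption is
needed. Davaux \cite{Davaux} obtained the sharp estimate for certain spin
manifolds by $L^2$-index theory. In dimension three, Munteanu and Jiaping Wang
proved the estimate and its rigidity with harmonic functions (see
\cite{MW24,MW26}). In higher dimensions, Jinmin Wang and Bo Zhu proved the
following theorem. Here a closed connected oriented manifold $M^n$ with
fundamental group $\Gamma$ is \emph{rationally essential} if $[M]$ has nonzero
image in $H_n(B\Gamma;\Q)$.

\begin{theorem}[Wang--Zhu, see {\cite[Theorem~1.2]{WZ24}} and {\cite[Theorem~1.2]{WZ26}}]
\label{thm:WZ}
Let $(M^n,g)$ be closed and rationally essential, with $\Sc_g\geq-n(n-1)$.
Assume in addition that
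\begin{itemize}
\item the universal cover $\widetilde M$ is spin,
\item the Strong Novikov Conjecture holds for $\pi_1(M)$.
\end{itemize}
Then $\lambda_1(\widetilde M,\widetilde g)\leq (n-1)^2/4$, and equality implies
that $g$ is hyperbolic.
\end{theorem}

Further estimates and rigidity results, based on twisted Dirac operators, are due
to Bei--Cecchini \cite{BC} and Liu \cite{Liu1,Liu2,Liu3}. Without a spin
assumption, Chai--Sun \cite{ChaiSun} obtained related spectral obstructions for
connected sums with tori in dimensions at most seven. Two recent preprints of
OpenAI need neither a spin structure nor a condition on the group. The first
shows that a rationally essential manifold has no metric of positive scalar
curvature \cite{OAI1}. The second bounds the Urysohn width of complete manifolds
with $-4\Delta+\Sc\geq1$ \cite{OAI2}. For aspherical $M$ with
$\Sc_g\geq-n(n-1)$, the latter yields the nonsharp bound
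$\lambda_1(\widetilde M,\widetilde g)\leq n(n-1)/4$.

\medskip

We show that both additional assumptions in Theorem~\ref{thm:WZ} can be dropped.
We also replace the separate bounds on $\Sc_g$ and $\lambda_1$ by one spectral
quantity. For a metric $h$ on $\widetilde M$, put
\[
    L_h=-\frac{4n}{n-1}\Delta_h+\Sc_h,\qquad
    \Lambda(h)=\inf_{0\neq f\in C_c^\infty(\widetilde M)}
    \frac{\int_{\widetilde M} fL_hf\,dV_h}{\int_{\widetilde M} f^2\,dV_h}.
\]

\begin{theorem}\label{thm:main}
Let $M^n$, $n\geq2$, be a closed rationally essential manifold, and let $g$ be
any Riemannian metric on $M$. Then
\[
    \Lambda(\widetilde g)\leq0 .
\]
Equality holds if and only if $g$ has constant nonpositive sectional curvature.
\end{theorem}

Since $\Lambda(\widetilde g)\geq\frac{4n}{n-1}\lambda_1(\widetilde M,\widetilde g)+\min\Sc_g$,
and constant curvature $-a^2$ gives $\lambda_1=a^2(n-1)^2/4$, we obtain the
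following.

\begin{corollary}\label{cor:sharp}
Let $(M^n,g)$, $n\geq 2$, be closed and rationally essential, with
$\Sc_g\geq-n(n-1)$. Then
\[
    \lambda_1(\widetilde M,\widetilde g)\leq\frac{(n-1)^2}{4},
\]
with equality if and only if $(M,g)$ is hyperbolic.
\end{corollary}

Hyperbolic manifolds show that the coefficient $4n/(n-1)$ cannot be increased.
The remaining topological assumption cannot be omitted either. If $N^{n-2}$ is
closed and hyperbolic, $n\geq4$, then on the universal cover of $N\times S^2(r)$
one has $\Lambda=2r^{-2}-2(n-3)/(n-1)$. This is positive for small $r$, and zero
for one value of $r$.

A manifold which maps with nonzero degree to an aspherical manifold is
rationally essential. Together with Cheeger's inequality, this gives a geometric
version of the result.

\begin{corollary}\label{cor:aspherical}
Let $M^n$, $n\geq2$, be closed, connected and oriented, with a map of nonzero
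degree to a closed oriented aspherical $n$-manifold. If $\Sc_g\geq-n(n-1)$, then
$(\widetilde M,\widetilde g)$ has bottom spectrum at most $(n-1)^2/4$ and
Cheeger constant at most $n-1$. Equality in either bound forces $(M,g)$ to be
hyperbolic.
\end{corollary}

This covers every closed aspherical manifold, after passing to the orientation
cover if necessary. It also covers manifolds such as $N^4\#\mathbb{CP}^2$ with
$N$ hyperbolic, whose universal covers are not spin.

\subsection*{Difficulties of the proof}

Without a Dirac operator, we must use hypersurfaces. The condition $\Lambda>0$
then enters through a positive function $u$ on $\widetilde M$ with
$Lu\geq\varepsilon u$. Three problems arise.

First, $u$ need not be invariant under deck transformations, so it gives no
curvature condition on $M$ itself. The proof in \cite{OAI1} introduces an
auxiliary parameter manifold for topological reasons. We let $u$, and later the
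metric too, depend on this parameter. Convex combinations of the translates of
$u$ then form an equivariant family, and Theorem~\ref{thm:family} obstructs such
families.

Second, weighted scalar curvature corresponds to the operator $-4\Delta+\Sc$,
whose positivity is a stronger condition than that of $L$. A conformal change
closes this gap, but it may distort distances exponentially. In
Lemma~\ref{lem:conformal} we stretch the conformal metric along a graph until
the conformal factor is, up to a bounded error, slowly varying. The factor can
then be removed. This step produces the sharp constant.

Third, there is no limiting spinor in the equality case. We use that $L$ is the
conformal Laplacian of $\widetilde M\times S^1$ on $S^1$-invariant functions, so
that each positive solution of $Lu=0$ defines a scalar-flat metric. If none of
these is Ricci-flat, we deform $\widetilde g$, in a way that depends on $u$, and
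contradict Theorem~\ref{thm:family}. This is a version of the classical argument
of Bourguignon and Kazdan \cite{Kazdan}. As in \cite{WZ26}, we finish with a
Bochner formula, but X.~Wang's theorem is not needed.

Several ideas below are due to others. The parameter manifold, the shortening of
many functions at a logarithmic cost through a telescoping trace, and the final
reduction to a torical band appear in \cite{OAI1}. Lemmas~\ref{lem:shorten}
and~\ref{lem:degree} are variants of those steps, and
Proposition~\ref{prop:stretch} is essentially the graph comparison in
\cite[Section~3]{OAI2}. We prove all three in full, since we need them for
weighted metrics that depend on the parameter. A prescribed mean curvature graph
followed by a conformal change was used by Z.~Wang and J.~Zhu \cite{WangJZhu}
for scalar curvature with quadratic decay.

\subsection*{Organization of the paper}
Section~\ref{sec:ingredients} collects the band inequality, the stretching
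formula and an existence result for the graph equation.
Section~\ref{sec:estimate} proves the obstruction for families and deduces
$\Lambda\leq0$. Section~\ref{sec:rigidity} treats the equality case.

\section{Some analytic ingredients}\label{sec:ingredients}

The only obstruction to positive scalar curvature that we quote is Gromov's
inequality for over-torical bands, in a form independent of the dimension.

\begin{theorem}[see {\cite[Section~2]{Gromov}}]\label{thm:band}
Let $V^k$ be a compact oriented Riemannian manifold with
$\partial V=\partial_-V\sqcup\partial_+V$ and $\Sc\geq\sigma>0$. Suppose that
there is a map $V\to\T^{k-1}\times[-1,1]$ of nonzero degree which sends
$\partial_\pm V$ to $\T^{k-1}\times\{\pm1\}$. Then
$\dist(\partial_-V,\partial_+V)\leq2\pi/\sqrt\sigma$.
\end{theorem}

We use this for large $k$, where the proof in \cite{Gromov} rests on the work of
Schoen--Yau \cite{SY}; compare \cite{CS}. For other proofs of band and cube
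inequalities in all dimensions, see \cite[Theorem~A.4]{Jia} and \cite{Bi}.

For a metric $h$ and a function $\psi$, called the weight, we write
\[
    S(h,\psi)=\Sc_h-2\Delta_h\psi-|d\psi|_h^2,\qquad
    \divv_\psi v=\divv_h v+v(\psi).
\]
The operator $\divv_\psi$ depends only on the measure $e^\psi dV_h$. In
dimension $n$, the conformal change formulas for $\Sc$ and $\Delta$ give
\begin{equation}\label{eq:conformal}
    e^{2\chi}S\bigl(e^{2\chi}h,\psi-(n-1)\chi\bigr)
    =S(h,\psi)+2\langle d\psi,d\chi\rangle_h-(n-1)|d\chi|_h^2 .
\end{equation}

The second ingredient describes how $S$ changes when $h$ is stretched along a
gradient and the measure is kept fixed. A \emph{profile} is a smooth function
$w$ on $[0,\infty)$ with $w(0)=1$, $w'>0$ and $yw'(y)\leq2w(y)$. Put
$\alpha(y)=\bigl(\frac{w(y)-1}{yw(y)}\bigr)^{1/2}$, which is smooth and positive
on $[0,\infty)$. For a smooth function $f$, set
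\[
    t=|df|_h,\qquad W=\sqrt{w(t^2)},\qquad v=\alpha(t^2)\nabla f,\qquad
    r=|v|_h=\sqrt{1-W^{-2}},
\]
\[
    H=\divv_\psi v,\qquad
    h_f=h+\frac{W^2-1}{t^2}\,df\otimes df,\qquad \psi_f=\psi-\log W .
\]
Then $h_f$ is a smooth metric, and
\begin{equation}\label{eq:inverse}
    h_f\geq h,\qquad h_f^{-1}=h^{-1}-v\otimes v,\qquad |df|_{h_f}=t/W.
\end{equation}

\begin{proposition}\label{prop:stretch}
Where $df\neq0$, with $\nu=\nabla f/t$, one has
\begin{equation}\label{eq:stretch}
    S(h_f,\psi_f)\geq S(h,\psi)+H^2+2v(H)+\nu(r)^2 .
\end{equation}
For the profile $w(y)=1+y$, one has everywhere
\begin{equation}\label{eq:stretch-graph}
    S(h_f,\psi_f)\geq S(h,\psi)+H^2+2v(H)+|d\log W|_{h_f}^2 .
\end{equation}
\end{proposition}

\begin{proof}
Near a point with $df\ne0$, write $h=t^{-2}df^2+h_\Sigma$, where $\Sigma$
denotes the level sets of $f$. Let $\II$ be their second fundamental form, and
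let a prime denote differentiation along $\nu$. The Gauss equation and the
variation of mean curvature give
\begin{align*}
    \Sc_h&=\Sc_\Sigma-2(\tr\II)'-(\tr\II)^2-|\II|^2-2t\Delta_\Sigma(t^{-1}),\\
    \Delta_h\psi&=\psi''+(\tr\II)\psi'+\Delta_\Sigma\psi
    -\langle d_\Sigma\log t,d_\Sigma\psi\rangle .
\end{align*}
With $\mathcal H=\divv_\psi\nu$, these combine to
\begin{equation}\label{eq:foliation}
    S(h,\psi)=S(h_\Sigma,\psi-\log t)-|d_\Sigma\log t|^2-|\II|^2
    -\mathcal H^2-2\mathcal H'.
\end{equation}
For a function $a$, put
\begin{align*}
    J(a)&=\bigl(\divv_\psi(a\nu)\bigr)^2+2a\bigl(\divv_\psi(a\nu)\bigr)'\\
    &=a^2(\mathcal H^2+2\mathcal H')+2(a^2)'\mathcal H+(a^2)''-(a')^2 .
\end{align*}
Passing to $(h_f,\psi_f)$ divides $t$, $\nu$ and $\II$ by $W$. It leaves
$h_\Sigma$, $\psi-\log t$ and the weighted measure unchanged. In particular, the
term $\mathcal H^2+2\mathcal H'=J(1)$ in \eqref{eq:foliation} becomes $J(1/W)$.
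Since $W^{-2}+r^2=1$,
\[
    J(1)-J(1/W)=J(r)+(r')^2+\bigl((1/W)'\bigr)^2=H^2+2v(H)+W^2(r')^2 .
\]
By the definition of a profile, $d\log W=\mu\,d\log t$ with $0\leq\mu\leq2$. Hence
\[
    S(h_f,\psi_f)-S(h,\psi)
    =H^2+2v(H)+W^2(r')^2+r^2|\II|^2+\mu(2-\mu)|d_\Sigma\log t|^2,
\]
which proves \eqref{eq:stretch}. If $w(y)=1+y$, then $\mu\leq1$, and so
\[
    |d\log W|^2_{h_f}=r^2W^2(r')^2+\mu^2|d_\Sigma\log t|^2
    \leq W^2(r')^2+\mu(2-\mu)|d_\Sigma\log t|^2 .
\]
Thus \eqref{eq:stretch-graph} holds on the closure of $\{df\neq0\}$. It is
trivial wherever $f$ is locally constant.
\end{proof}

The last ingredient produces the functions $f$. From now on, $(M^n,g)$ is
closed, connected and oriented, $\Gamma=\pi_1(M)$ and $X=\widetilde M$. The
lifted metric is also denoted by $g$. A \emph{parameter bundle} is a flat bundle
\[
    Z=(\widehat U\times X)/\Gamma\longrightarrow U,
\]
where $U$ is open in some $\R^m$ and $\widehat U\to U$ is a principal
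$\Gamma$-covering, not necessarily connected. A \emph{fibre metric} on $Z$ is a
smooth family of metrics $h_b$ on $X$, $b\in\widehat U$, with
$\gamma^*h_{\gamma b}=h_b$. The constant family $g$ is an example. For a fibre
metric and functions on $Z$, the operators $d$, $\divv_\psi$, $L_h$, $S$ and the
stretching above are all taken along the fibres.

\begin{proposition}\label{prop:existence}
Let $h$ be a fibre metric on $Z$ which equals $g$ outside a compact set, and let
$\psi,\tau,\rho\in C_c^\infty(Z)$. Fix a profile, constants $\theta,A>0$, and a
smooth function $\beta$ on $[0,\infty)$ bounded between two positive constants.
Let $s$ stand for either $f-\rho$ or $\log(f/A)-\rho$. Then there is
$f\in C^\infty(Z)$ with
\begin{equation}\label{eq:pde}
    |s|<\frac{\pi}{2\theta},\qquad
    \divv_\psi v=e^\tau\beta(|df|_h^2)\tan(\theta s).
\end{equation}
\end{proposition}

\begin{proof}
We first work on one fibre, which is complete and has bounded geometry. Let
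$f_0$ and $f_\pm$ be the functions determined by $s=0$ and $s=\pm\pi/(2\theta)$.
Write the right-hand side of the equation as $\beta\,k(x,f)$. Then
$\partial_fk$ has a positive lower bound, and $k\to\pm\infty$ uniformly as
$f\to f_\pm(x)$. Outside a compact set, $k$, $f_0$ and $f_\pm$ do not depend on $x$.

In the space $C^{2,1/2}(X)$ with the uniform H\"older norm, consider the convex
open set $\mathcal O=\{f:\inf(f_+-f)>0,\ \inf(f-f_-)>0\}$ and the map
$\mathcal Q(f)=\divv_\psi v-\beta k$. The linearization of $\mathcal Q$ has
principal coefficients
\[
    a^{ij}=\alpha h^{ij}+2\alpha'\,\nabla^if\,\nabla^jf,
\]
whose eigenvalues $\alpha$ and $dr/dt$ are positive. Its zeroth order
coefficient is $-\beta\,\partial_fk\leq-c<0$. We use Omori's maximum principle
\cite{Omori}: for a bounded $C^2$ function on $X$, there is a maximizing
sequence along which the gradient is $o(1)$ and the Hessian is at most $o(1)$.
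It shows that the linearization is injective. Solving Dirichlet problems on an
exhaustion and applying Schauder estimates shows that it maps onto
$C^{0,1/2}(X)$. Averaging the linearization along a segment shows that
$\mathcal Q$ is injective on $\mathcal O$.

We solve $\mathcal Q(f)=(1-\lambda)\mathcal Q(f_0)$ for $\lambda\in[0,1]$. The
set of solvable $\lambda$ is open and contains $0$, so it remains to find
uniform estimates. Note that $\mathcal Q(f_0)$ has compact support, and that
each solution in $\mathcal O$ has bounded derivatives of all orders.

Along an Omori sequence for $f-f_+$, we have $df=df_++o(1)$ and
$\nabla^2f\leq\nabla^2f_++o(1)$. Hence $\divv_\psi v\leq C$, and so $k\leq C$,
along this sequence. This bounds $\inf(f_+-f)$ from below, uniformly in
$\lambda$. The same applies to $\inf(f-f_-)$. Therefore $k$ and its derivatives
are uniformly bounded along the solutions.

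Next, commuting derivatives gives
\[
    \langle d\divv_\psi v,df\rangle
    =\tfrac12\divv_\psi\bigl(a\,d(t^2)\bigr)
    -a^{ij}\nabla_i\nabla_lf\,\nabla_j\nabla^lf
    -(\Ric_h-\nabla^2\psi)(v,\nabla f).
\]
Along an Omori sequence for $t^2$, the right-hand side is at most $Ct+o(1)$,
because $|v|<1$. By the equation, the left-hand side is at least
$ct^2-Ct-o(1)$. Thus $\sup t\leq 2C/c$, and the equations are uniformly
elliptic. The interior H\"older estimate for the gradient
\cite[Theorem~13.1]{GT} and Schauder estimates bound all derivatives. So the set
of solvable $\lambda$ is closed.

We have found a unique solution in $\mathcal O$ on each fibre. In a local
trivialization of $Z$, the data depend smoothly on the parameter and vary only
on a compact subset of $X$. The implicit function theorem, applied in each
$C^{j,1/2}(X)$, shows that these solutions form a smooth function on $Z$.
\end{proof}

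Below, curvature and gradient bounds are needed only on a given compact set
$K\subset Z$. Before each use of Proposition~\ref{prop:existence}, we therefore
cut off the data outside a neighbourhood of $K$, so that the metric equals $g$
and the weight vanishes outside a compact set.

\section{Proof of the sharp estimate}\label{sec:estimate}

Both assertions of Theorem~\ref{thm:main} come from the following obstruction.

\begin{theorem}\label{thm:family}
Suppose that there are constants $\varepsilon,C_0>0$ with the following
property. For every parameter bundle $Z$ and every compact set $K\subset Z$,
there are a fibre metric $h$ and a positive function $u\in C^\infty(Z)$ with
\begin{equation}\label{eq:family}
    h\geq g,\qquad L_hu\geq\varepsilon u,\qquad |du|_h\leq C_0u
    \qquad\text{on }K.
\end{equation}
Then $M$ is not rationally essential.
\end{theorem}

For a positive function $u$ we always write $u=e^{(n-1)\phi/2}$, so that
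\begin{equation}\label{eq:Lu}
    u^{-1}L_hu=\Sc_h-2n\Delta_h\phi-n(n-1)|d\phi|_h^2 .
\end{equation}

\subsection{From the sharp operator to weighted scalar curvature}

\begin{lemma}\label{lem:conformal}
If \eqref{eq:family} holds, then there are a fibre metric $h'$ and a weight
$\psi'$ with $h'\geq g$ and $S(h',\psi')\geq\varepsilon_1$ on $K$. The constant
$\varepsilon_1>0$ depends only on $\varepsilon$ and $C_0$.
\end{lemma}

\begin{proof}
We may assume that $\phi$ and $h-g$ have compact support. All estimates are on
$K$. Put $a=|d\phi|_h$ and $C_1=2C_0$, so that $a\leq C_1$. Let
$\hat h=e^{2\phi}h$. Formula \eqref{eq:conformal}, with $\psi=n\phi$ and
$\chi=\phi$, and \eqref{eq:Lu} give
\begin{equation}\label{eq:hardy}
    e^{2\phi}S(\hat h,\phi)=u^{-1}L_hu+a^2\geq\varepsilon+a^2 .
\end{equation}
The sharp constant is used here: the coefficient $1$ of $a^2$ is exactly what is
needed to complete a square below. Set
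\[
    \theta=\frac1{4C_1}\min\Bigl\{1,\frac{\varepsilon}{1+2C_1^2}\Bigr\},\qquad
    \ell=\frac\pi{2\theta},
\]
and let $A>0$ be a constant to be chosen. Proposition~\ref{prop:existence},
applied to $(\hat h,\phi)$ with $w(y)=1+y$, gives a positive function $f$ with
\[
    s=\log(f/A)-\phi\in(-\ell,\ell),\qquad
    H=e^{-\phi}\kappa,\quad\text{where }\kappa=\tan(\theta s).
\]
Since $v(f)\geq0$ and $|v(\phi)|\leq|d\phi|_{\hat h}=e^{-\phi}a$, we have
\[
    e^{2\phi}v(H)\geq-a|\kappa|-a\theta(1+\kappa^2).
\]
Moreover, $1+\kappa^2\leq1+2C_1^2+2(|\kappa|-a)^2$. By \eqref{eq:hardy} and the
choice of $\theta$,
\[
    e^{2\phi}\bigl(S(\hat h,\phi)+H^2+2v(H)\bigr)
    \geq\varepsilon+(|\kappa|-a)^2-2C_1\theta(1+\kappa^2)\geq\frac\varepsilon2 .
\]
Hence \eqref{eq:stretch-graph} yields
\begin{equation}\label{eq:after-graph}
    S(\hat h_f,\phi-\log W)\geq\frac\varepsilon2e^{-2\phi}+|d\log W|^2_{\hat h_f}.
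\end{equation}

We now undo the conformal change, using $\chi=\log(f/A)=\phi+s$ in place of
$\phi$. Put
\[
    \bar h=e^{-2\chi}\hat h_f,\qquad\bar\psi=\phi-\log W+(n-1)\chi .
\]
Then $\bar h\geq e^{-2\ell}h$, and
\[
    |d\phi|_{\bar h}\leq C_1e^\ell,\qquad
    |d\chi|_{\bar h}=A^{-1}|df|_{\hat h_f}\leq A^{-1}.
\]
Apply \eqref{eq:conformal} to $(\bar h,\bar\psi)$ and use
\eqref{eq:after-graph}. With all norms taken in $\bar h$, we obtain
\begin{align*}
    S(\bar h,\bar\psi)
    &\geq\frac\varepsilon2e^{2s}+|d\log W|^2
      -2\langle d\phi-d\log W,d\chi\rangle-(n-1)|d\chi|^2\\
    &\geq\frac\varepsilon2e^{-2\ell}-\frac{2C_1e^\ell}{A}-\frac n{A^2}.
\end{align*}
As $\ell$ does not depend on $A$, this is at least $\varepsilon e^{-2\ell}/4$
for large $A$. We take $h'=e^{2\ell}\bar h$, $\psi'=\bar\psi$ and
$\varepsilon_1=\varepsilon e^{-4\ell}/4$.
\end{proof}

\subsection{Shortening many functions}

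The error in the next lemma involves only the dimension of the fibres and the
logarithm of the multiplicity.

\begin{lemma}\label{lem:shorten}
Let $h$ be a fibre metric, $\psi$ a weight, and $K\subset Z$ a compact set. Let
$\rho_1,\dots,\rho_q\in C_c^\infty(Z)$ be nonnegative, with $|d\rho_i|_h\leq1$
on $K$. Suppose that no point lies in more than $N$ of their supports, where
$N\geq3$. Then, for all $\sigma,\eta>0$, there are a fibre metric $h'$, a weight
$\psi'$ and smooth functions $\rho_i'\geq0$ such that
\begin{enumerate}
\item $\supp\rho_i'\subset\supp\rho_i$ and
      $|\rho_i'-\rho_i|\leq200\sqrt{n\log N/\sigma}$ on $Z$;
\item $|d\rho_i'|_{h'}\leq\eta$ and $S(h',\psi')\geq S(h,\psi)-\sigma$ on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Claim.} If instead $|d\rho_i|_h\leq\lambda$ on $K$, then the conclusion
holds with $\eta=\lambda/2$ and with the error $41\lambda\sqrt{n\log N/\sigma}$
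in (1).

\medskip

The lemma follows by applying the claim finitely many times, with
$\lambda=2^{-j}$ and with $2^{-j-1}\sigma$ in place of $\sigma$, for
$j=0,1,\dots$. Indeed, $41\sqrt2\sum_{j\geq0}2^{-j/2}<200$.

To prove the claim, we multiply the $\rho_i$ by a constant and assume
$\lambda=4$. Set
\[
    \delta=\frac1N,\qquad p=1-\frac1{\log N}\in(0,1),\qquad
    c=\frac\sigma{150n},\qquad \ell=\pi\sqrt{\frac{2\log N}{c}}.
\]
Let $\kappa$ be the solution of
\[
    \kappa'=c+\frac{1-p}8\kappa^2,\qquad\kappa(0)=0 .
\]
It is a positive multiple of $\tan(\pi s/2\ell)$. Fix a smooth function $\chi$
on $\R$ with $\chi=0$ on $(-\infty,1]$, $0\leq\chi'\leq1$ and
$\chi(y)\geq y-2$. Then
\[
    w(y)=1+\delta^2y+\chi(y)
\]
is a profile, since $yw'(y)\leq\delta^2y+2+\chi(y)\leq2w(y)$. For this profile,
\begin{equation}\label{eq:threshold}
    t/W\leq\sqrt2\ \text{ for all }t,\qquad r\leq\delta\ \text{ if }t\leq1 .
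\end{equation}
Finally, let $\beta=(r^2+\delta^2)^{p/2}$, which is a smooth function of $t^2$.
Since $r<1$ and $\delta^{p-1}=e$,
\begin{equation}\label{eq:beta}
    r\leq\beta\leq e(r+\delta),\qquad 0\leq r\,\frac{d\beta}{dr}\leq p\beta .
\end{equation}

Put $(h_0,\psi_0)=(h,\psi)$. Given $(h_{i-1},\psi_{i-1})$, we use
Proposition~\ref{prop:existence} to solve
\[
    H=\beta\,\kappa(f_i-\rho_i),\qquad|f_i-\rho_i|<\ell,
\]
and we let $(h_i,\psi_i)$ be the pair obtained by stretching along $f_i$. Denote
the corresponding vector field by $v_i$. We estimate
$\mathcal D_i=S(h_i,\psi_i)-S(h_{i-1},\psi_{i-1})$ on $K$. The quantities $t$
and $r$ refer to $f_i$ and $h_{i-1}$.

Where $df_i\neq0$, \eqref{eq:stretch} and \eqref{eq:beta} give
\begin{align*}
    \mathcal D_i
    &\geq H^2+2\kappa'\beta\bigl(rt-v_i(\rho_i)\bigr)
      +2\kappa\,r\frac{d\beta}{dr}\,\nu(r)+\nu(r)^2\\
    &\geq(1-p^2)H^2+2\kappa'\beta\bigl(rt-v_i(\rho_i)\bigr).
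\end{align*}
The resulting inequality extends by continuity to the closure of
$\{df_i\neq0\}$, and both sides vanish where $f_i$ is locally constant. So it
holds at every point of $K$. Since $h\leq h_{i-1}$, we have
$|v_i(\rho_i)|\leq4|v_i|_h\leq4r\leq4\beta$. The quadratic part of $\kappa'$
therefore contributes at least $-(1-p)H^2$, which is absorbed by $(1-p^2)H^2$.
Thus
\[
    \mathcal D_i\geq2c\beta\bigl(rt-v_i(\rho_i)\bigr).
\]
Consider a point of $K$ where the right-hand side is negative. It lies in
$\supp\rho_i$. If $t\leq1$ there, then $r\leq\delta$. If $t\geq1$, then
$r\leq rt\leq4|v_i|_h$. In both cases $\beta\leq e(4|v_i|_h+2\delta)$.
Consequently, on all of $K$,
\[
    \mathcal D_i\geq-8ec\bigl(5|v_i|_h^2+\delta^2\mathbf 1_{\supp\rho_i}\bigr).
\]
By \eqref{eq:inverse}, $\sum_iv_i\otimes v_i=h^{-1}-h_q^{-1}\leq h^{-1}$. Taking
the trace gives $\sum_i|v_i|_h^2\leq n$. Hence
\[
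    S(h_q,\psi_q)-S(h,\psi)\geq-8ec(5n+N\delta^2)\geq-150nc=-\sigma .
\]

Take $(h',\psi')=(h_q,\psi_q)$ and $\rho_i'=\ell\chi(f_i/\ell)$. Where
$\rho_i=0$ we have $f_i<\ell$, so $\rho_i'=0$. Since $f_i>-\ell$, we have
$|\rho_i'-f_i|\leq2\ell$, and therefore
\[
    |\rho_i'-\rho_i|\leq3\ell\leq41\cdot4\sqrt{n\log N/\sigma}.
\]
Finally, $|d\rho_i'|_{h'}\leq|df_i|_{h_i}\leq\sqrt2<2$ on $K$, by
\eqref{eq:inverse} and \eqref{eq:threshold}. This proves the claim.
\end{proof}

\subsection{Maps of nonzero degree}

Fix $o\in X$, and let $D$ be the closed ball of radius $\diam M$ about $o$. Its
translates cover $X$. For $R\geq4\diam M$, choose a nonnegative
$\rho\in C_c^\infty(B_R(o))$ with $|d\rho|_g\leq1$ and $\rho\geq R/2$ on $D$. Put
\[
    N_R=\#\{\gamma\in\Gamma:\dist(o,\gamma o)\leq2R\}.
\]
By volume comparison, $\log N_R=O(R)$. Let $P$ be the Rips complex with vertex
set $\Gamma$, whose simplices are the sets with
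$\dist(\gamma o,\gamma'o)\leq2R$ for all pairs of elements. It is locally
finite, $\dim P<N_R$, and $\Gamma$ acts on it properly and cocompactly. We give
it the $\ell^1$-metric.

Given a parameter bundle $Z$, put $Y=(\widehat U\times P)/\Gamma$. Call a smooth
function $\varrho\geq0$ on $\widehat U\times X$ \emph{admissible} if it vanishes
outside $\widehat U\times B_R(o)$ and is positive on $\widehat U\times D$. For
example, $\rho$ is admissible. Each admissible function defines a map
\begin{equation}\label{eq:F}
    F_\varrho\colon Z\to Y,\qquad
    F_\varrho[b,x]=\left[b,\
    \frac{\sum_\gamma\varrho(\gamma^{-1}b,\gamma^{-1}x)\,\gamma}
         {\sum_\gamma\varrho(\gamma^{-1}b,\gamma^{-1}x)}\right].
\end{equation}

\begin{lemma}\label{lem:degree}
Suppose that $M$ is rationally essential. Then there are a parameter bundle $Z$
with $m\leq2N_R$, a compact set $K\subset Z$, a point $*\in S^{m+n}$ and a
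Lipschitz map $\Theta\colon Y\to S^{m+n}$ with the following property. For every
admissible $\varrho$, the map $\Theta\circ F_\varrho$ equals $*$ outside $K$ and
has nonzero degree.
\end{lemma}

\begin{proof}
All chains have rational coefficients. Let $C^*=C_c^*(P)$ be the complex of
finitely supported alternating cochains. Each $C^j$ is a direct sum of modules
induced from finite subgroups, and is thus projective over $\Q\Gamma$. Summation
over $\Gamma$ identifies $\Q\otimes_\Gamma C^*$ with the complex of invariant
cochains on $P$.

For $\varrho=\rho$, the second component of \eqref{eq:F} is a proper equivariant
map $X\to P$. An equivariant simplicial approximation of it sends $[X]$ to an
invariant locally finite cycle $z$. Choose an invariant alternating cocycle
$\omega\colon\Gamma^{n+1}\to\Q$ whose class in $H^n(B\Gamma;\Q)$ is nonzero on
$[M]$. Its restriction to $P$ corresponds to a cocycle
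$c\in\Q\otimes_\Gamma C^n$. The number $c(z)$ is the sum of $\omega$ over the
images of one lift of each oriented $n$-simplex of $M$. Therefore
$c(z)=\langle\omega,[M]\rangle\neq0$.

Take a simplicial model of $B\Gamma$. Since $C^*$ is a bounded complex of
projective modules, the augmentation induces a quasi-isomorphism
\[
    C_*(E\Gamma)\otimes_\Gamma C^*\longrightarrow\Q\otimes_\Gamma C^* .
\]
So the class of $c$ lifts to a cycle
$\hat c\in\bigoplus_jC_j(E\Gamma)\otimes_\Gamma C^{n+j}$. This cycle is carried
by the preimage of a finite subcomplex $B\subset B\Gamma$ with $\dim B<N_R$.
Choose $m\in\{2N_R-1,2N_R\}$ such that $m+n$ is odd. Embed $B$ in $\R^m$, and
let $U$ be an open neighbourhood which retracts onto $B$. Define $\widehat U$ by
pulling back $E\Gamma\to B\Gamma$.

Triangulate $U$. The chain complex of the dual cell decomposition of
$\widehat U$ is equivariantly isomorphic to $C_c^{m-*}(\widehat U)$, and its
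augmentation corresponds to evaluation on $[\widehat U]$. After a cellular
approximation of the inclusion $B\to U$, the cycle $\hat c$ thus gives a cocycle
\[
    \xi\in\bigl(C_c^*(\widehat U)\otimes_\Gamma C_c^*(P)\bigr)^{m+n}=C_c^{m+n}(Y).
\]
The locally finite class $(F_\rho)_*[Z]$ is represented by
$([\widehat U]\times z)/\Gamma$. The value of $\xi$ on it is $\pm c(z)\neq0$.

Let $Y_0\subset Y$ be a finite subcomplex whose interior contains the closed
cells in the support of $\xi$, and let $Y_1$ be its frontier. Since $m+n$ is
odd, the map $S^{m+n}\to K(\mathbb Z,m+n)$ is a rational equivalence. By Serre's
theorem \cite{Serre}, a nonzero multiple of $[\xi]\in H^{m+n}(Y_0,Y_1)$ is
therefore the pullback of the generator under a map
$\Theta\colon(Y_0,Y_1)\to(S^{m+n},*)$. We make $\Theta$ Lipschitz by simplicial
approximation, and extend it by $*$. Then $\Theta\circ F_\rho$ has nonzero degree.

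The set $Y_0$ lies in the image of $U_0\times P_0$, for a compact set
$U_0\subset\widehat U$ and a finite subcomplex $P_0\subset P$. Let $K$ be the
image in $Z$ of $U_0\times\bigcup_\gamma\overline{B_R(\gamma o)}$, where
$\gamma$ runs over the vertices of $P_0$. Then $F_\varrho^{-1}(Y_0)\subset K$
for every admissible $\varrho$. The admissible functions form a convex set, so
the degree does not depend on $\varrho$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:family}}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Suppose that $M$ is rationally essential. Let $\varepsilon_1$ be the constant of
Lemma~\ref{lem:conformal}, and put $N=(2N_R+1)N_R$. Since $\log N=O(R)$, we can
fix $R$ so large that
\begin{equation}\label{eq:R}
    200\sqrt{2n\log N/\varepsilon_1}\leq R/4 .
\end{equation}
Take $Z$, $K$ and $\Theta$ from Lemma~\ref{lem:degree}. By the hypothesis and
Lemma~\ref{lem:conformal}, there is a pair $(h,\psi)$ with $h\geq g$ and
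$S(h,\psi)\geq\varepsilon_1$ on $K$. Let $\eta>0$. Below, $c$ and $C$ denote
positive constants independent of $\eta$.

Lift a triangulation of $U$ to $\widehat U$, and let $O_a$ be the open star of a
vertex $a$ of $\widehat U$. Choose a partition of unity
$\chi_a\in C_c^\infty(O_a)$, and functions $\zeta_a\in C_c^\infty(O_a)$ with
values in $[0,1]$ and $\zeta_a=1$ on $\supp\chi_a$. As $O_a\times X$ embeds in
$Z$, we may regard
\[
    \rho_a(b,x)=\zeta_a(b)\rho(x)
\]
as an element of $C_c^\infty(Z)$. If $[b,x]\in\supp\rho_a$, then
$\gamma^{-1}x\in B_R(o)$ and $\gamma^{-1}b\in O_a$ for some $\gamma$. Given
$(b,x)$, there are at most $N_R$ choices of $\gamma$, and then at most $m+1$
choices of $a$. So the supports have multiplicity at most $N$. For the same
reason, only finitely many of them meet $K$.

Apply Lemma~\ref{lem:shorten} to these finitely many functions, with
$\sigma=\varepsilon_1/2$. We obtain $(h',\psi')$ and functions $\rho'_a$. For
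the remaining indices, put $\rho_a'=\rho_a$. Define
\[
    \varrho(b,x)=\sum_a\chi_a(b)\,\rho_a'[b,x].
\]
This function vanishes outside $\widehat U\times B_R(o)$, and
$|\varrho-\rho|\leq R/4$ by \eqref{eq:R}. Thus it is admissible, and the
denominator in \eqref{eq:F} is at least $R/4$. Also $|d\varrho|_{h'}\leq\eta$ at
all points over $K$. Hence the derivative of $F_\varrho$ along the fibres has
norm at most $C\eta$ on $K$.

Using the flat structure, give $Z$ the Riemannian metric $G=T^2|db|^2+h'_b$. In
the rescaled coordinates $Tb$, all parameter derivatives of $h'$ and $\psi'$
tend to zero as $T\to\infty$. So the weighted scalar curvature $S(G,\psi')$ of
the total space converges to $S(h',\psi')$, uniformly on $K$. The horizontal
derivative of $F_\varrho$ also tends to zero on $K$. For large $T$, we therefore
have $S(G,\psi')\geq\varepsilon_1/3$ on $K$, and $\Theta\circ F_\varrho$ is
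$C\eta$-Lipschitz on $(Z,G)$.

Fix an embedded band $\T^{m+n-1}\times[-1,1]\subset S^{m+n}\setminus\{*\}$.
Approximate $\Theta\circ F_\varrho$ uniformly by a smooth map which is constant
outside a compact set and transverse to the boundary of this band. The preimage
of the band lies in $K$, and one of its components $V$ maps to the band with
nonzero degree. The Lipschitz bound gives
$\dist_G(\partial_-V,\partial_+V)\geq c/\eta$.

The metric $G+e^{2\psi'/j}g_{\T^j}$ on $V\times\T^j$ has scalar curvature
$S(G,\psi')-|d\psi'|_G^2/j$, where $d\psi'$ is now the full differential. This
is at least $\varepsilon_1/4$ for large $j$. Theorem~\ref{thm:band} then gives
$c/\eta\leq4\pi/\sqrt{\varepsilon_1}$, which is false for small $\eta$.
\end{proof}

\subsection{The inequality in Theorem~\ref{thm:main}}\label{sub:inequality}

Let $M$ be rationally essential. Then $\Gamma$ is infinite, so $X$ is noncompact.
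Hence, for a complete metric $h$ on $X$ and a number $\lambda\leq\Lambda(h)$,
the equation $L_hu=\lambda u$ has a positive solution (see
\cite[Theorem~1]{FCS}). Let $\mathcal C$ be the set of positive solutions of
$L_gu=\Lambda(g)u$ on $X$. It is a nonempty, convex, $\Gamma$-invariant cone. By
the Harnack inequality and Schauder estimates,
\begin{equation}\label{eq:harnack}
    \sup_{u\in\mathcal C}\,\sup_X|\nabla^j\log u|<\infty
    \qquad\text{for every }j\geq1 .
\end{equation}

Fix $u_0\in\mathcal C$. Given a parameter bundle $Z$, choose a smooth function
$\vartheta\geq0$ on $\widehat U$ whose translates form a locally finite
partition of unity. Then
\begin{equation}\label{eq:ub}
    u_b(x)=\sum_{\gamma\in\Gamma}\vartheta(\gamma^{-1}b)\,u_0(\gamma^{-1}x)
\end{equation}
defines a smooth function on $Z$, and $u_b\in\mathcal C$ for all $b$. If
$\Lambda(g)>0$, this function and $h=g$ satisfy \eqref{eq:family}, with
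constants independent of $Z$. This contradicts Theorem~\ref{thm:family}. Hence
$\Lambda(g)\leq0$.

\section{Proof of the rigidity statement}\label{sec:rigidity}

Throughout this section, $M$ is rationally essential and $\Lambda(g)=0$ on $X$.
For $u=e^{(n-1)\phi/2}\in\mathcal C$, put
\[
    E_u=\Ric_g-(n-1)\bigl(\nabla^2\phi-d\phi\otimes d\phi\bigr)
    -\bigl(\Delta\phi+(n-1)|d\phi|^2\bigr)g .
\]
This is the restriction to $TX$ of the Ricci tensor of the scalar-flat metric
$e^{2\phi}(g+d\theta^2)$ on $X\times S^1$. By \eqref{eq:harnack}, the tensors
$E_u$ and their derivatives are bounded uniformly in $u$.

\subsection{A Ricci-flat conformal metric}

\begin{lemma}\label{lem:limit}
There exists $u\in\mathcal C$ with $E_u\equiv0$.
\end{lemma}

\begin{proof}
Assume that there is none. All constants in this proof are independent of
$u\in\mathcal C$. We first show that, for some $c>0$,
\begin{equation}\label{eq:coercive}
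    \int_X\bigl(|d\zeta|^2+|E_u|^2\zeta^2\bigr)u^2\geq c\int_X\zeta^2u^2
    \qquad\text{for all }\zeta\in C_c^\infty(X).
\end{equation}
There is a bounded connected smooth domain $\Omega\supset D$ with
$\inf_{u\in\mathcal C}\int_\Omega|E_u|^2>0$. Otherwise, we could find an
exhaustion $\Omega_j$ of $X$ and $u_j\in\mathcal C$ with $u_j(o)=1$ and
$\int_{\Omega_j}|E_{u_j}|^2\to0$. By \eqref{eq:harnack}, a subsequence would
converge to some $u\in\mathcal C$ with $E_u\equiv0$.

If $\bar\zeta$ is the mean of $\zeta$ over $\Omega$, then
\[
    \bar\zeta^2\int_\Omega|E_u|^2
    \leq2\int_\Omega|E_u|^2\zeta^2+C\int_\Omega(\zeta-\bar\zeta)^2 .
\]
So the Poincar\'e inequality gives
$\int_\Omega\zeta^2\leq C\int_\Omega(|d\zeta|^2+|E_u|^2\zeta^2)$. By
\eqref{eq:harnack}, we may insert the weight $u^2$ on both sides after enlarging
$C$. Since $\mathcal C$ is $\Gamma$-invariant, the same inequality holds on
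every translate of $\Omega$. These translates cover $X$ with bounded
multiplicity, and summing over them proves \eqref{eq:coercive}.

\medskip

Next we vary the metric in the direction of a symmetric tensor $k$, keeping $u$
fixed. By \eqref{eq:Lu} and the standard variation formulas,
\begin{align*}
    \frac{d}{d\tau}\Big|_{\tau=0}u^{-1}L_{g+\tau k}u
    ={}&\divv\divv k-\Delta\tr k-\langle\Ric_g,k\rangle
       +2n\langle k,\nabla^2\phi\rangle\\
    &+2n(\divv k)(\nabla\phi)-n\langle d\tr k,d\phi\rangle
       +n(n-1)k(\nabla\phi,\nabla\phi)\\
    ={}&-\langle k,E_u\rangle+u^{-2}\divv(u^2\xi),
\end{align*}
where
\[
    \xi=\divv k-d\tr k+(n+1)k(\nabla\phi,\cdot)-(\tr k)\,d\phi .
\]
The second equality follows by expanding
$u^{-2}\divv(u^2\xi)=\divv\xi+(n-1)\xi(\nabla\phi)$.

Take $k=-E_u$ and $g_u=g-\tau E_u$, with $\tau>0$ small. Then $\xi$ is uniformly
bounded, and
\[
    u^{-1}L_{g_u}u\;dV_{g_u}
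    =\bigl(\tau|E_u|^2+\tau u^{-2}\divv(u^2\xi)+O(\tau^2)\bigr)\,dV_g .
\]
For $\zeta\in C_c^\infty(X)$, integration by parts and \eqref{eq:coercive} give
\begin{align*}
    \int_Xu\zeta\,L_{g_u}(u\zeta)\,dV_{g_u}
    &=\int_X\Bigl(\frac{4n}{n-1}|d\zeta|_{g_u}^2
       +\zeta^2u^{-1}L_{g_u}u\Bigr)u^2\,dV_{g_u}\\
    &\geq\int_X\bigl(2|d\zeta|^2+\tau|E_u|^2\zeta^2
       -C\tau|\zeta||d\zeta|-C\tau^2\zeta^2\bigr)u^2\,dV_g\\
    &\geq(c\tau-C'\tau^2)\int_X\zeta^2u^2\,dV_g .
\end{align*}
We can thus fix $\tau,\varepsilon>0$ such that $g/2\leq g_u\leq2g$ and
$\Lambda(g_u)\geq\varepsilon$ for every $u\in\mathcal C$.

\medskip

Now let $Z$ be a parameter bundle and $K\subset Z$ a compact set. With $u_b$ as
in \eqref{eq:ub}, the metrics $h_b=g_{u_b}$ form a fibre metric $h$. On any
fibre there is a positive solution of $L_{h_b}\hat u=\varepsilon\hat u$. The
metrics $g_u$ have uniformly bounded geometry, so $|d\hat u|_{h_b}\leq C\hat u$,
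with $C$ independent of $b$ and $Z$. Extend $\hat u$ constantly in a local
trivialization. By continuity,
\[
    L_h\hat u\geq\frac\varepsilon2\hat u,\qquad|d\hat u|_h\leq2C\hat u
\]
on the part of $K$ over a neighbourhood of the given point of $U$. Both
inequalities are preserved under convex combinations whose coefficients are
constant along the fibres. A partition of unity on $U$ therefore gives a
positive function on $Z$ which satisfies them on all of $K$. This function and
the fibre metric $2h\geq g$ satisfy \eqref{eq:family}, with constants
independent of $Z$ and $K$. This contradicts Theorem~\ref{thm:family}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequality was proved in Section~\ref{sub:inequality}. If $g$ has constant
curvature $-a^2\leq0$, then
$\Lambda=\frac{4n}{n-1}\cdot\frac{a^2(n-1)^2}{4}-n(n-1)a^2=0$.

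Conversely, suppose that $\Lambda=0$, and take $u$ from Lemma~\ref{lem:limit}.
Put $\mu=|d\phi|^2$. By \eqref{eq:Lu},
$\Sc_g=2n\Delta\phi+n(n-1)\mu$, and hence $\tr E_u=\Delta\phi+(n-1)\mu$. So
$E_u=0$ gives
\begin{gather*}
    \Delta\phi=-(n-1)\mu,\qquad \Sc_g=-n(n-1)\mu,\\
    \Ric_g=(n-1)\bigl(\nabla^2\phi-d\phi\otimes d\phi\bigr).
\end{gather*}
In particular, $\mu$ is $\Gamma$-invariant, and it attains its maximum on $X$.

Let $B=\nabla^2\phi+\mu g-d\phi\otimes d\phi$. The identities above imply
\[
    |B|^2=|\nabla^2\phi|^2-(n-1)\mu^2-\langle d\mu,d\phi\rangle .
\]
They also turn the Bochner formula for $\phi$ into
\[
    \frac12\Delta\mu
    =|\nabla^2\phi|^2-(n-1)\mu^2-\frac{n-1}2\langle d\mu,d\phi\rangle
    =|B|^2-\frac{n-3}2\langle d\mu,d\phi\rangle .
\]
By the strong maximum principle, $\mu=a^2$ for a constant $a\geq0$. It follows
that $B=0$ and $\Ric_g=-(n-1)a^2g$.

Suppose that $a>0$. Then $s=\phi/a$ satisfies $|ds|=1$ and
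$\nabla^2s=-a(g-ds^2)$. The flow of $\nabla s$ identifies $X$ with
$\R\times\Sigma$, with the metric
\[
    g=ds^2+e^{-2as}g_\Sigma .
\]
A plane tangent to $\Sigma$ has sectional curvature $e^{2as}\sec_\Sigma-a^2$.
This is bounded in $s$ because $M$ is compact, so $\Sigma$ is flat. Hence $g$
has constant curvature $-a^2$.

Suppose that $a=0$. Then $g$ is Ricci-flat. By the Cheeger--Gromoll theorem
\cite{CG}, $X$ is the Riemannian product of some $\R^k$ with a compact manifold,
and $\Gamma$ contains $\mathbb Z^k$ with finite index. Since
$H_n(B\Gamma;\Q)\neq0$, we must have $k=n$. Thus $g$ is flat.
\end{proof}

\end{document}
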